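\documentclass{article}
\usepackage[utf8]{inputenc}
\usepackage[margin=0.8in]{geometry}
\usepackage{amsmath,amsfonts,amsthm,amssymb}

\newcommand{\eps}{\varepsilon}
\newcommand{\F}{\mathbb{F}}
\newcommand{\bit}{\{0,1\}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator*{\E}{\mathbb{E}}
\newtheorem{theorem}{Theorem}
\newtheorem{definition}{Definition}
\newtheorem{question}{Question}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}

\title{Binary Relaxed Locally Decodable Codes\\ of Polynomial Length with Six Queries}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle
\begin{abstract}
Binary relaxed locally decodable codes need exponential length if the decoder reads two bits, but have polynomial length if it reads a large enough constant number of bits. Block et al.\ (CCC'23) asked at which number of queries polynomial length first becomes possible. The classical constructions have been estimated to use at least $10^7$ queries, and the recent $15$-query code of Grigorescu et al.\ has superpolynomial length. We construct a binary linear code of polynomial length with a $6$-query decoder of error $3/8+\eps$ and a $7$-query decoder of error $1/4+\eps$. We also prove a matching converse: a linear code whose decoder beats error $1/2$ with five queries, $3/8$ with six, or $1/4$ with seven is an ordinary locally decodable code with logarithmically many queries. Unless such codes can have polynomial length, the answer for linear codes is thus exactly six for error below $1/2$, and exactly seven for error $1/3$. Finally, we show that non-adaptive $4$-query relaxed decoding implies $4$-query local decoding even for non-linear codes.
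\end{abstract}

\section{Introduction}
In local decoding, a message $x\in\bit^k$ is stored as a codeword $C(x)\in\bit^n$, an adversary corrupts a small fraction of the codeword, and we must recover a requested bit $x_i$ after reading only a few positions. Codes that allow this are called locally decodable codes (LDCs), and were formalized by Katz and Trevisan~\cite{KT00}. With two queries the length must be exponential~\cite{KW04}. For any larger constant number of queries, the known constructions have superpolynomial length, see e.g.~\cite{Yek08,Efr12}, while the known lower bounds are only polynomial~\cite{KW04,AGKM23}.

\paragraph{Relaxed Decoding.}
Ben-Sasson, Goldreich, Harsha, Sudan and Vadhan~\cite{BGHSV06} found that far shorter codes exist if the decoder may give up when it notices corruption. We use the definition in the form given in~\cite{GKMM25}.

\begin{definition}[RLDCs and LDCs]
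A code $C:\bit^k\to\bit^n$ is a \emph{$(q,\delta,s)$-RLDC} if there is a randomized decoder that, given $i\in[k]$, reads at most $q$ positions of a word $y\in\bit^n$ and outputs $0$, $1$ or $\bot$, such that for all $x$ and $i$:
\begin{enumerate}
\item if $y=C(x)$, the output is always $x_i$;
\item if $y$ differs from $C(x)$ in at most $\delta n$ positions, the output is $1-x_i$ with probability at most $s$.
\end{enumerate}
The code is a \emph{$(q,\delta,s)$-LDC} if some $q$-query decoder outputs $x_i$ with probability at least $1-s$ whenever $y$ differs from $C(x)$ in at most $\delta n$ positions.
\end{definition}

We call $s$ the \emph{error}. The two usual conventions are to require $s=1/3$, or to allow any constant $s<1/2$. All codes in this paper are binary unless we say otherwise, and \emph{linear} means linear over $\F_2$.

For large constant $q$ there are RLDCs of length $k^{1+O(1/q)}$~\cite{BGHSV06,AS21}. For $q=2$, on the other hand, Block et al.~\cite{BBC23} proved that the length must be exponential. They raised the following problem.

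\begin{question}[\cite{BBC23}]\label{q:main}
What is the smallest $q$ for which there are $q$-query RLDCs of polynomial length?
\end{question}

Grigorescu, Kumar, Manohar and Mon~\cite{GKMM25} took up this question. They estimate that the construction of~\cite{BGHSV06} needs at least $10^7$ queries to reach error below $1/2$. They also point out that ruling out even $q=3$ would give a superpolynomial lower bound for $3$-query LDCs, which is a long-standing open problem. On the lower bound side, the natural goal is therefore to show that an RLDC with few queries is already an LDC. They proved:

\begin{theorem}[\cite{GKMM25}]\label{thm:previous}
Every linear $(3,\delta,1/2-\eps)$-RLDC is a $(3,\Omega(\eps\delta),1/3)$-LDC. There is a linear $(15,\Omega(1),1/3)$-RLDC of length $k^{O(\log\log k)}$ that is not an LDC with any constant number of queries.
\end{theorem}

Since this length is superpolynomial, Theorem~\ref{thm:previous} gives no upper bound for Question~\ref{q:main}. Over a sufficiently large constant alphabet, Gur, Minzer, Weissenberg and Zheng~\cite{GMWZ25} obtained three queries and length $\tilde O(k^2)$. Each of their queries reads a whole symbol, so this does not give a small number of bit queries either.

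\subsection{Our Contributions}
Define
\[
s_5=\frac12,\qquad s_6=\frac38,\qquad s_7=\frac14 .
\]
Our main result is a code of polynomial length that approaches these three errors.

\begin{theorem}\label{thm:upper}
For every constant $\eps>0$ and all large $k$, there is a linear code $C:\bit^k\to\bit^n$ with $n=k^{O(1)}$ that is a $(q,\eps/8,s_q+\eps)$-RLDC for each $q\in\{5,6,7\}$, with non-adaptive decoders. Moreover, if this code is a $(t,1/k,s)$-LDC for some $s<1/2$, then $t=\Omega(k)$. The implicit constants depend on $\eps$.
\end{theorem}

Thus six queries suffice for error below $1/2$, and seven for error $1/3$. This improves both the number of queries and the length in Theorem~\ref{thm:previous}.

As in~\cite{BGHSV06}, we store a good code together with a PCP of proximity for each message bit. We amplify these proofs by parallel repetition~\cite{Raz98}, encode the answers with the Hadamard code, and analyse the decoder by H\aa stad's Fourier method~\cite{Has01}. The decoder evaluates two sums of four bits which share one query, an economy familiar from~\cite{ST00}. One sum is a consistency check and the other is the output. To get down to six queries we drop one of two particular queries at random. Either omission alone can be exploited, but the adversary cannot exploit both at once.

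\paragraph{A Matching Converse.}
The three constants are exactly the points at which relaxed decoding starts to imply ordinary local decoding.

\begin{theorem}\label{thm:lower}
Let $q\in\{5,6,7\}$ and $\eps>0$. Every linear $(q,\delta,s_q-\eps)$-RLDC of length $n$, with a possibly adaptive decoder, is a $(t,\delta/(3t),1/3)$-LDC for some $t=O(\eps^{-1}\log n)$.
\end{theorem}

For comparison, the general reduction in~\cite{GKMM25} yields a $q$-query LDC, but needs error below $2^{-\lfloor q/2\rfloor}$. For $q=5,6,7$ these values are $1/4$, $1/8$ and $1/8$.

Together, Theorems~\ref{thm:upper} and~\ref{thm:lower} show unconditionally that $s_q$ is the infimum of the errors of $q$-query linear RLDCs that are not decodable with $O(\log n)$ queries in the sense of Theorem~\ref{thm:lower}. We know of no code of polynomial length that is decodable in this sense. Reed--Muller codes, for example, use $(\log k)^{1+\Omega(1)}$ queries at polynomial length. For Question~\ref{q:main} we obtain:

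\begin{corollary}\label{cor:main}
Suppose that there are no linear $(t,\Omega(1/t),1/3)$-LDCs with $t=O(\log k)$ and polynomial length. Then the smallest number of queries for linear RLDCs of polynomial length and constant $\delta>0$ is six if any constant error below $1/2$ is allowed, and seven if the error is $1/3$.
\end{corollary}

The hypothesis is used only for the lower bounds. It is stronger than the corresponding hypothesis for constant-query LDCs, and we do not know whether that one would suffice.

Like the reductions in~\cite{GKMM25}, the proof of Theorem~\ref{thm:lower} corrupts only a small exceptional set of positions. We use two attacks. The first fills the exceptional set from the encoding of a wrong message, and works well when few queries fall outside the set. The second satisfies almost all constraints that involve at most two exceptional positions, and works well when few queries fall inside. The second attack relies on decomposing a constraint graph into clusters of small radius, which Ben-Sasson, Harsha, Lachish and Matsliah~\cite{BHLM09} used to bound the soundness of short $3$-query PCPs of proximity.

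\paragraph{Non-Linear Codes.}
Cheng, Li and Mao~\cite{CLM26} extended the reduction of~\cite{GKMM25} to non-linear codes whose error is sufficiently small in terms of $q$. Our last result handles error $1/3$ for up to four queries.

\begin{theorem}\label{thm:nonlinear}
Let $q\in\{3,4\}$. Every $(q,\delta,1/3)$-RLDC with a non-adaptive decoder, linear or not, is a $(q,\delta/6400,1/2-1/3200)$-LDC.
\end{theorem}

For constant $\delta$, such codes therefore have length $\tilde\Omega(k^3)$ when $q=3$~\cite{AGKM23} and $\tilde\Omega(k^2)$ when $q=4$~\cite{KW04}. Unless $4$-query LDCs of polynomial length exist, the answer to Question~\ref{q:main} for arbitrary codes with non-adaptive decoders and error $1/3$ lies between five and seven. We do not determine its exact value for non-linear codes.

\section{Construction from PCPs of Proximity}\label{sec:upper}
This section proves Theorem~\ref{thm:upper}. We describe a linear code by a list of vectors in $\F_2^k$, and say that a position \emph{stores} $c$ if its value on message $x$ is $\ip{c}{x}$. We write $e_i$ for the $i$'th unit vector.

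We need two known results. The first says that good linear codes have short PCPs of proximity whose proofs are linear in the input.

\begin{lemma}[Section 3 of~\cite{GGK15}, building on~\cite{BGHSV06}]\label{lem:pcpp}
There is a constant $q_0$ such that the following holds. Let $W\subseteq\F_2^N$ be a subspace of dimension at least $N/20$ and minimum distance at least $N/4$. Then there are a linear map $\Pi$ from $W$ to strings of length $N^{O(1)}$, and a non-adaptive verifier that reads at most $q_0$ bits of a pair $(w,\pi)$, such that:
\begin{enumerate}
\item the verifier always accepts $(w,\Pi(w))$ for $w\in W$;
\item if $w$ has distance at least $N/8$ from $W$, the verifier rejects $(w,\pi)$ with probability at least $1/2$, for every $\pi$.
\end{enumerate}
\end{lemma}

The verifier in~\cite{GGK15} rejects with probability proportional to the distance. The form above follows by repeating it a constant number of times and reading every position it might query on the chosen coins.

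The second result concerns games in which a referee sends correlated questions to two non-communicating players. The \emph{value} of a game is the best winning probability of the players.

\begin{lemma}[\cite{Raz98}]\label{lem:raz}
For all $\gamma,\tau>0$ and every integer $K$ there is an $R$ such that the following holds. If a two-player one-round game has value at most $1-\gamma$ and each player has at most $K$ possible answers, then the probability of winning all of $R$ independent copies played in parallel is at most $\tau$.
\end{lemma}

The plan is to turn the false claim ``$x_i=1$'' about the all-zero message into a game of small value, and then to show that misleading our decoder requires playing this game well.

\paragraph{The Base Code.}
Let $N=10k$. Fix vectors $g_1,\dots,g_N\in\F_2^k$, and write $G(x)=(\ip{g_p}{x})_{p\in[N]}$, such that:
\begin{enumerate}
\item[(a)] $G(x)$ has weight at least $N/4$ for every $x\neq0$;
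\item[(b)] no $e_i$ lies in the span of at most $k/20$ of the vectors $g_p$.
\end{enumerate}
Random vectors have these properties when $k$ is large. By Hoeffding's inequality, (a) fails with probability at most $2^ke^{-N/8}=o(1)$. There are at most $(200e)^{k/20}\le2^{k/2}$ subsets of $[N]$ of size at most $k/20$, and the sum over a non-empty subset is uniform. Hence (b) fails with probability at most $k2^{-k/2}$.

\paragraph{The Game.}
Fix $i\in[k]$ and apply Lemma~\ref{lem:pcpp} to $W=\{G(x):x_i=0\}$. The map
\[
\Phi(x)=\bigl(G(x+x_ie_i),\ \Pi(G(x+x_ie_i))\bigr)
\]
is linear, and the verifier always accepts its values. Write $\Phi(x)=(\ip{h_j}{x})_{j\in[M]}$, where $M=k^{O(1)}$. For $p\in[N]$ we have
\begin{equation}\label{eq:hp}
h_p=g_p+G(e_i)_p\, e_i .
\end{equation}
The referee samples the verifier's query set $Q\subseteq[M]$, an independent uniform $p\in[N]$, and then a uniform $j\in Q\cup\{p\}$. Let $V_{Q,p}$ be the span of $e_i$ and the vectors $h_{j'}$ with $j'\in Q\cup\{p\}$. By~\eqref{eq:hp}, it contains $g_p$. The first player receives $(Q,p)$ and answers with a linear functional $\beta:V_{Q,p}\to\F_2$. The second player receives $j$ and answers with a bit $\alpha$. They win if
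\[
\beta(e_i)=1,\qquad \beta(g_p)=0,\qquad \beta(h_j)=\alpha .
\]

\begin{lemma}\label{lem:game}
The value of this game is at most $1-1/(8(q_0+1))$.
\end{lemma}

We prove the lemma at the end of the section. Each player has at most $2^{q_0+2}$ answers, so by Lemma~\ref{lem:raz} there is a constant $R=R(\eps)$ for which the $R$-fold game has value at most $\eps^2/4$. Its questions are tuples $\mathbf Q=((Q_1,p_1),\dots,(Q_R,p_R))$ and $\mathbf j=(j_1,\dots,j_R)$. Put $\mathbf p=(p_1,\dots,p_R)$ and, for $u,w\in\F_2^R$, define
\[
V_{\mathbf Q}=\sum_{r=1}^R V_{Q_r,p_r},\qquad h_{\mathbf j}(u)=\sum_{r=1}^R u_rh_{j_r},\qquad g_{\mathbf p}(w)=\sum_{r=1}^R w_rg_{p_r}.
\]
When $\mathbf Q$ and $\mathbf j$ are asked together, $e_i$, $h_{\mathbf j}(u)$ and $g_{\mathbf p}(w)$ all lie in $V_{\mathbf Q}$.

\paragraph{Constructing the Code.}
The code has three kinds of positions.
\begin{enumerate}
\item For every $i$ and every question $\mathbf Q$ of its game, a table $B_{i,\mathbf Q}$ with one position storing $v$ for each $v\in V_{\mathbf Q}$.
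\item For every $i$ and every question $\mathbf j$ of its game, a table $A_{i,\mathbf j}$ with one position storing $h_{\mathbf j}(u)$ for each $u\in\F_2^R$.
\item A \emph{shared part}, in which every pair $(\mathbf p,w)\in[N]^R\times\F_2^R$ has the same number of positions, all storing $g_{\mathbf p}(w)$.
\end{enumerate}
There are polynomially many tables, each of constant size. We choose the number of copies in the shared part just large enough that the tables make up at most a $1/k$ fraction of the code. The length is then $n=k^{O(1)}$.

\paragraph{Decoding a Bit.}
To decode $x_i$, sample questions $\mathbf Q,\mathbf j$ as the referee does. Sample also $v\in V_{\mathbf Q}$ and $u,u',w,w'\in\F_2^R$, uniformly and independently. Let $B$ and $A$ be the contents of the tables $B_{i,\mathbf Q}$ and $A_{i,\mathbf j}$ in the received word. Let $L(w)$ denote the result of reading a fresh uniformly random copy of $(\mathbf p,w)$ in the shared part. Compute over $\F_2$
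\begin{align*}
\mathrm{check}&=B(v)+B\bigl(v+h_{\mathbf j}(u)+g_{\mathbf p}(w)\bigr)+A(u)+L(w),\\
\mathrm{value}&=B(v)+B\bigl(v+h_{\mathbf j}(u')+g_{\mathbf p}(w')+e_i\bigr)+A(u')+L(w').
\end{align*}
The decoder outputs the value if the check is $0$, and outputs $\bot$ otherwise. This takes seven queries.

To \emph{omit $A$} from one of the two sums is to delete both its $A$ term and its shift by $h_{\mathbf j}$. To \emph{omit $L$} is to delete both its $L$ term and its shift by $g_{\mathbf p}$. Each omission saves one query. The $6$-query decoder flips a fair coin, and either omits $L$ from the check or omits $A$ from the value. The $5$-query decoder omits both $A$ and $L$ from the value.

In every case, on the codeword $C(x)$ the check is $0$ and the value is $x_i$.

\paragraph{Analysis.}
Adding $C(x)$ to the received word preserves the check and adds $x_i$ to the value. We may therefore assume $x=0$, and bound the probability of output $1$ on a word of weight at most $\delta n$, where $\delta=\eps/8$.

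There are at most two queries to the shared part. Each is uniform over that part, which has at least $n/2$ positions. Resetting the shared part to zero thus changes the probability of output $1$ by at most $4\delta=\eps/2$. From now on $L=0$, while the tables are arbitrary.

Fix $\mathbf Q$, $\mathbf j$ and the omissions. Expand $F(v)=(-1)^{B(v)}$ as $\sum_\beta\hat F(\beta)(-1)^{\beta(v)}$, where $\beta$ ranges over the linear functionals on $V_{\mathbf Q}$. Define
\[
a_\beta=\E_u\,(-1)^{A(u)+\beta(h_{\mathbf j}(u))},\qquad \ell_\beta=\E_w\,(-1)^{\beta(g_{\mathbf p}(w))}.
\]
Here $a_\beta\in[-1,1]$ is the Fourier coefficient of $(-1)^A$ at $(\beta(h_{j_1}),\dots,\beta(h_{j_R}))$. The number $\ell_\beta$ is $1$ if $\beta(g_{p_r})=0$ for all $r$, and is $0$ otherwise.

Let $\lambda_\beta$ be the product $a_\beta\ell_\beta$, with the first factor removed if the check omits $A$ and the second removed if it omits $L$. Define $\lambda'_\beta$ in the same way for the value. Conditioned on $v$, the check and the value are independent. The conditional expectations of $(-1)^{\mathrm{check}}$ and $(-1)^{\mathrm{value}}$ are $F(v)F_0(v)$ and $F(v)F_1(v)$, where
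\[
F_0(v)=\sum_\beta\lambda_\beta\hat F(\beta)(-1)^{\beta(v)},\qquad
F_1(v)=\sum_\beta(-1)^{\beta(e_i)}\lambda'_\beta\hat F(\beta)(-1)^{\beta(v)}.
\]
Using $F^2=1$ and Parseval's identity, the probability of output $1$ is
\begin{equation}\label{eq:fourier}
\frac14\E_v\,(1+FF_0)(1-FF_1)=\frac14\E_v\,(F+F_0)(F-F_1)=\frac14\sum_\beta\hat F(\beta)^2\,\Psi_\beta,
\end{equation}
where $\Psi_\beta=(1+\lambda_\beta)(1-(-1)^{\beta(e_i)}\lambda'_\beta)$. Writing $a=a_\beta$ and $\ell=\ell_\beta$, the values of $\Psi_\beta$ are as follows.
\begin{center}
\begin{tabular}{l|c|c|c|c}
decoder & $(\lambda_\beta,\lambda'_\beta)$ & $\ell=0$ & $\ell=1,\ \beta(e_i)=0$ & $\ell=1,\ \beta(e_i)=1$\\ \hline
$7$ queries & $(a\ell,a\ell)$ & $1$ & $1-a^2$ & $(1+a)^2$\\
$6$ queries, check omits $L$ & $(a,a\ell)$ & $1+a$ & $1-a^2$ & $(1+a)^2$\\
$6$ queries, value omits $A$ & $(a\ell,\ell)$ & $1$ & $0$ & $2(1+a)$\\
$5$ queries & $(a\ell,1)$ & $0$ or $2$ & $0$ & $2(1+a)$
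\end{tabular}
\end{center}
Call $\beta$ \emph{valid} if it belongs to the last column. For $q=6$, average the two middle rows. In each case the result is at most $4s_q$ if $\beta$ is not valid, and at most $4s_q+3|a_\beta|$ if it is. We now use $\sum_\beta\hat F(\beta)^2=1$, average~\eqref{eq:fourier} over the questions, and apply the Cauchy--Schwarz inequality. This bounds the probability of output $1$ by
\[
s_q+\E_{\mathbf Q,\mathbf j}\sum_{\beta\text{ valid}}\hat F(\beta)^2|a_\beta|
\ \le\ s_q+\Bigl(\E_{\mathbf Q,\mathbf j}\sum_{\beta\text{ valid}}\hat F(\beta)^2a_\beta^2\Bigr)^{1/2}.
\]
The expression in parentheses is the winning probability of the following strategy in the $R$-fold game. The first player knows $B$, picks $\beta$ with probability $\hat F(\beta)^2$, and answers with its restrictions to the spaces $V_{Q_r,p_r}$. The second player knows $A$, and answers $\alpha\in\F_2^R$ with probability equal to the squared Fourier coefficient of $(-1)^A$ at $\alpha$. The expression is therefore at most $\eps^2/4$. Adding the $\eps/2$ for the shared part, the error is at most $s_q+\eps$.

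\paragraph{Ordinary Decoding.}
Choose $x$ uniformly and set all the tables of $C(x)$ to zero. This corrupts at most $n/k$ positions. Fix the coins of a decoder that makes at most $k/(20R)$ queries, possibly adaptively. The vectors it queries in the shared part lie in the span of at most $k/20$ of the $g_p$, so by (b) they do not span $e_i$. Hence $x_i$ is uniform conditioned on the decoder's view, and the decoder is correct with probability at most $1/2$. This proves Theorem~\ref{thm:upper}, up to Lemma~\ref{lem:game}.

\paragraph{Proof of Lemma~\ref{lem:game}.}
We may assume that the players are deterministic, so the second player's strategy is a string $\alpha\in\F_2^M$. Call $(Q,p)$ \emph{bad} if there is no $\beta$ with $\beta(e_i)=1$, $\beta(g_p)=0$ and $\beta(h_j)=\alpha_j$ for all $j\in Q\cup\{p\}$. On a bad pair the players lose with probability at least $1/(q_0+1)$. It remains to show that the pair is bad with probability at least $1/8$.

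By~\eqref{eq:hp}, the conditions $\beta(e_i)=1$ and $\beta(g_p)=0$ force $\beta(h_p)=G(e_i)_p$. So we are done if $(\alpha_1,\dots,\alpha_N)$ differs from $G(e_i)$ in at least $N/8$ positions. Otherwise $(\alpha_1,\dots,\alpha_N)$ has distance at least $N/8$ from $W$, since $G(e_i)$ has distance at least $N/4$ from $W$ by (a). The verifier then rejects $\alpha$ with probability at least $1/2$. Every functional $\beta$ has the form $\ip{\cdot}{x}$ for some $x$, so $(\beta(h_j))_{j\in Q}$ is a view of $\Phi(x)$, which the verifier accepts. Thus the pair is bad whenever the verifier rejects $\alpha$. \qed

\section{Lower Bound for Linear Codes}\label{sec:lower}
This section proves Theorem~\ref{thm:lower}. Let position $j$ of the code store $c_j\in\F_2^k$. Adaptivity is removed by the following result.

\begin{lemma}[Theorem 3 of~\cite{GKMM25}, for perfect completeness]\label{lem:nonadaptive}
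A linear $(q,\delta,s)$-RLDC with an adaptive decoder is also a $(q,\delta,s)$-RLDC with a non-adaptive decoder.
\end{lemma}

Fix an index $i$, and let $Q$ be the random query set of a non-adaptive decoder. Since the decoder never fails on codewords, it must output $1$ on any word that agrees on $Q$ with some $C(z)$ with $z_i=1$. We say that such a word \emph{fools} $Q$.

We also use the region growing lemma of Leighton and Rao~\cite{LR99}. Its short proof is included at the end of the section.

\begin{lemma}\label{lem:regions}
Let $0<\eps<1$, and consider a multigraph on $m\ge2$ vertices with non-negative edge weights of total at most $28$. Its vertices can be partitioned into clusters, each inducing a connected graph of diameter $O(\eps^{-1}\log m)$, so that the edges between different clusters have total weight at most $\eps$.
\end{lemma}

Let $D$ be this diameter bound for $m=n+1$, and put $t=q+q^2D$. A \emph{decoding set} is a set of at most $t$ positions whose vectors sum to $e_i$. Take a maximal family of disjoint decoding sets, and let $H$ be its union.

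If $|H|>\delta n$, the family has more than $\delta n/t$ members. Any $\delta n/(3t)$ corruptions then touch less than a third of them, so summing over a random member decodes $x_i$ as required. We therefore assume $|H|\le\delta n$ and derive a contradiction, by finding a word supported on $H$ that fools $Q$ with probability more than $s_q-\eps$. Maximality of the family gives
\begin{equation}\label{eq:star}
\text{$e_i$ is not in the span of any $t$ or fewer vectors stored outside $H$.}
\end{equation}

\paragraph{Classes and Relations.}
A \emph{class} is a pair $\{c_j,c_j+e_i\}$ other than $\{0,e_i\}$. A class $\varphi$ is \emph{anchored} if one of its two vectors is stored outside $H$. By~\eqref{eq:star} only one of them can be, and we take it as the representative $c_\varphi$. The other classes are \emph{free}, and we choose their representatives arbitrarily.

An \emph{assignment} $r$ gives a bit to each free class, and gives $0$ to each anchored class. It defines a word $y$ as follows. If $c_j=c_\varphi+be_i$ with $b\in\F_2$, put $y_j=r(\varphi)+b$. If $c_j=be_i$, put $y_j=b$. By~\eqref{eq:star}, the word $y$ vanishes outside $H$, so it is within distance $\delta n$ of $C(0)$.

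Suppose the positions of $Q$ meet $f$ free classes and $a$ anchored classes, so that $f+a\le q$. A \emph{relation} of $Q$ is a set $S$ of these classes with $\sum_{\varphi\in S}c_\varphi=b(S)e_i$ for some $b(S)\in\F_2$. The relations form a vector space under symmetric difference. The word $y$ fools $Q$ provided that
\begin{equation}\label{eq:relations}
\sum_{\varphi\in S}r(\varphi)=b(S)\qquad\text{for every relation $S$ of $Q$.}
\end{equation}
Indeed, \eqref{eq:relations} says that the linear system consisting of $z_i=1$ and $\ip{c_\varphi}{z}=r(\varphi)$, for the classes $\varphi$ met by $Q$, is consistent. For any solution $z$, the codeword $C(z)$ agrees with $y$ on $Q$.

Let $K\subseteq\F_2^f$ be the projection of the space of relations to the free classes. Let $K'$ be the span of the words of weight at most two in $K$, and put $\rho=\dim K-\dim K'$. A complement of $K'$ in $K$ has no non-zero word of weight at most two. The Hamming balls of radius one around its words are therefore disjoint, which gives
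\begin{equation}\label{eq:hamming}
2^\rho(f+1)\le2^f .
\end{equation}
We now give two random assignments. Neither depends on the sampled set $Q$.

\paragraph{The Wrong Message Attack.}
Choose $z$ uniformly subject to $z_i=1$, and set $r(\varphi)=\ip{c_\varphi}{z}$ for every free class. For a relation $S$, let $\sigma(S)$ be the sum of the representatives of its anchored classes. Then
\[
\sum_{\varphi\in S}r(\varphi)=b(S)+\ip{\sigma(S)}{z}.
\]
Let $U$ be the image of the linear map $\sigma$ on the relations of $Q$. By~\eqref{eq:star} we have $e_i\notin U$, so~\eqref{eq:relations} holds with probability $2^{-\dim U}$. Clearly $\dim U\le a$. If $S$ has no free class, then $\sigma(S)=b(S)e_i$, and this must be $0$. Hence also $\dim U\le\dim K$. The attack thus fools $Q$ with probability at least
\[
2^{-\min\{a,\ \dim K\}}.
\]

\paragraph{The Cluster Attack.}
Form a multigraph whose vertices are the free classes and one extra vertex $o$, with $c_o=0$. For every possible query set $Q$ and every word of weight one or two in its space $K$, add an edge whose weight is the probability of $Q$. The edge joins the two classes of the word, or joins its only class to $o$. Each $Q$ contributes at most $7+\binom72=28$ edges, so Lemma~\ref{lem:regions} applies. Call $Q$ \emph{intact} if each of its edges lies inside a cluster. Then $Q$ is intact with probability at least $1-\eps$.

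Choose a root in every cluster, taking $o$ as the root of its own cluster, and let $\zeta(\varphi)$ be the root of the cluster of $\varphi$. An edge $\varphi\psi$ comes from a relation, so $c_\varphi+c_\psi$ is a multiple of $e_i$ plus a sum of at most $q$ anchored representatives. Summing along a path of length at most $D$ to the root, we fix for each free class an identity
\begin{equation}\label{eq:path}
c_\varphi=c_{\zeta(\varphi)}+b_\varphi e_i+\sigma_\varphi,
\end{equation}
where $b_\varphi\in\F_2$ and $\sigma_\varphi$ is a sum of at most $qD$ anchored representatives. Choose an independent uniform bit $\xi_\zeta$ for each root $\zeta\neq o$, put $\xi_o=0$, and set
\[
r(\varphi)=b_\varphi+\xi_{\zeta(\varphi)} .
\]

Condition~\eqref{eq:relations} is now a system of affine equations in the random bits, and the sum of two of its equations is again one of its equations. To see that the system is consistent, it is enough to check those equations in which all the random bits cancel. This happens when $S$ meets every cluster, other than that of $o$, in an even number of free classes. In that case the root vectors also cancel when we sum~\eqref{eq:path} over the free classes of $S$, and we get
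\[
\Bigl(b(S)+\sum_{\text{free }\varphi\in S}b_\varphi\Bigr)e_i=\sigma(S)+\sum_{\text{free }\varphi\in S}\sigma_\varphi .
\]
The right side is a sum of at most $q+q^2D=t$ vectors stored outside $H$. By~\eqref{eq:star} the coefficient on the left is zero, so the equation holds.

The linear part of the equation for $S$ depends linearly on the projection of $S$ to $K$. If $Q$ is intact, it vanishes on the words of weight at most two, and hence on $K'$. The system then has rank at most $\rho$. The attack thus fools an intact $Q$ with probability at least $2^{-\rho}$.

\paragraph{Analysis.}
Run one of the two attacks, chosen by a fair coin. We claim that every intact $Q$ is fooled with probability at least $s_q$. By~\eqref{eq:hamming}, there are three cases.

\textbf{(Case $\rho=0$)} The cluster attack always succeeds, so the probability is at least $1/2$.

\textbf{(Case $\rho=1$ and $f=3$)} Here $111\in K\setminus K'$. If $K$ had a word of weight one or two, its sum with $111$ would also have weight at most two, which would put $111$ in $K'$. So $\dim K=1$, and each attack succeeds with probability at least $1/2$.

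\textbf{(Case $f\ge4$)} Now~\eqref{eq:hamming} gives $\rho\le f-3$. Since $a\le q-f$, the probability is at least
\[
\tfrac12\bigl(2^{f-q}+2^{3-f}\bigr).
\]
This is the average of two integer powers of two with product $2^{3-q}$. It is at least $1/2$ for $q=5$, at least $3/8$ for $q=6$, and at least $1/4$ for $q=7$.

Averaging over $Q$, some fixed word $y$ makes the decoder output $1$ with probability at least $(1-\eps)s_q>s_q-\eps$. As $y$ is within distance $\delta n$ of $C(0)$, this is a contradiction. Hence $|H|>\delta n$ for every $i$, which proves Theorem~\ref{thm:lower}.

\paragraph{Proof of Lemma~\ref{lem:regions}.}
Let $\theta=\eps/56$. While vertices remain, pick one. Let $w_d$ be $28/m$ plus the weight of the edges inside the ball of radius $d$ around it, in the remaining graph. Take the least $d$ with $w_{d+1}\le(1+\theta)w_d$, make the ball of radius $d$ a cluster, and delete it. Since $28/m\le w_0\le w_d\le56$, we have $(1+\theta)^d\le2m$, and so $d=O(\eps^{-1}\log m)$. The edges from this cluster to the remaining vertices have weight at most $w_{d+1}-w_d\le\theta w_d$. The values $w_d$ of all the clusters sum to at most $56$, so the weight between clusters is at most $\eps$. \qed

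\section{Lower Bound for Non-Linear Codes}\label{sec:nonlinear}
This section proves Theorem~\ref{thm:nonlinear}. We again mix two attacks on a small set $H$, but without linear algebra to describe the constraints. The only difficult query sets will be those with two positions in $H$ and two outside. We treat these by sorting the possible constraints on two bits into types, as in the two-query lower bounds of Chung and Larsen~\cite{CL23} and Block et al.~\cite{BBC23}.

\paragraph{Finding the Exceptional Set.}
Fix $i$, and let $\eta=1/400$ and $m=\lfloor\delta n/q\rfloor+1$. For $b\in\bit$, let $\mu_b$ denote a distribution on the messages with $x_i=b$. A set of at most $q$ positions \emph{distinguishes} $\mu_0$ and $\mu_1$ if the two resulting distributions of the codeword on that set have total variation distance more than $\eta$.

Suppose first that every pair $\mu_0,\mu_1$ has $m$ disjoint distinguishing sets. A \emph{test} consists of $m$ disjoint sets of at most $q$ positions, each with a $\bit$-valued function of the bits in it. Its score on $x$ is the average of these functions on $C(x)$. By assumption, every pair $\mu_0,\mu_1$ has a test whose expected score is larger by at least $\eta$ under $\mu_1$. The minimax theorem then gives one distribution over tests whose expected score $p$ satisfies $p(x)-p(x')\ge\eta$ whenever $x_i=1$ and $x'_i=0$. Choose $\theta\in[0,1]$ with $p(x)\ge\theta+\eta/2$ and $p(x')\le\theta-\eta/2$ for all such $x,x'$.

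We decode as follows. With probability $1/2$, sample a test and evaluate a uniformly random one of its $m$ functions. Otherwise, output $1$ with probability $1-\theta$ and $0$ with probability $\theta$. On $C(x)$ this outputs $1$ with probability $1/2+(p(x)-\theta)/2$, so it is correct with probability at least $1/2+\eta/4$. Any $\eta\delta n/16$ corruptions touch at most an $\eta/4$ fraction of the sets of a test, and so cost at most $\eta/8$. This is the decoder required by Theorem~\ref{thm:nonlinear}.

In the remaining case, fix a pair $\mu_0,\mu_1$ without $m$ disjoint distinguishing sets, and let $H$ be the union of a maximal disjoint family of them. Then $|H|\le\delta n$, and no set of at most $q$ positions outside $H$ distinguishes the pair. We show that this contradicts relaxed decodability. The true message $x$ is drawn from $\mu_0$, and we change $C(x)$ only on $H$.

\paragraph{Types of Constraints.}
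Fix a query set $Q$. For $z\sim\mu_1$, let $\zeta$ and $\sigma$ be the restrictions of $C(z)$ to $Q\cap H$ and $Q\setminus H$, and let $\pi$ be the distribution of $\zeta$. Let $A(\sigma)$ be the set of patterns $\zeta$ that occur together with $\sigma$ with positive probability. It is empty if $\sigma$ has probability zero. A word that shows $\sigma$ outside $H$ and a pattern from $A(\sigma)$ inside $H$ fools $Q$.

Call $Q$ \emph{split} if $|Q\cap H|=|Q\setminus H|=2$, which can happen only for $q=4$. For split $Q$, a non-empty set $A(\sigma)\subseteq\bit^2$ has one of three types:
\begin{enumerate}
\item \textbf{Subcube type.} It prescribes the values of zero, one or both bits.
\item \textbf{XOR type.} It consists of the two patterns of one parity.
\item \textbf{OR type.} It consists of three patterns.
\end{enumerate}
Define
\[
W_Q=\E_{z\sim\mu_1}\pi(A(\sigma)),\qquad P_Q=\Pr_{z\sim\mu_1}[A(\sigma)\text{ has subcube type}],
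\]
with $P_Q=0$ if $Q$ is not split. These will be the success probabilities of our two attacks, up to small errors. They cannot both be small:

\begin{lemma}\label{lem:types}
For every query set $Q$, we have $3W_Q+P_Q\ge35/24$.
\end{lemma}

We prove the lemma at the end of the section.

\paragraph{The Wrong Message Attack.}
Fill $H$ from the encoding of an independent sample from $\mu_1$. If $C(x)$ shows $\sigma$ on $Q\setminus H$, this fools $Q$ with probability at least $\pi(A(\sigma))$. Since $Q\setminus H$ does not distinguish $\mu_0$ and $\mu_1$, the attack succeeds with probability at least $\E_QW_Q-\eta$.

\paragraph{The Voting Attack.}
Given a message, say that a split set $Q$ \emph{demands} the bit $b$ at $j\in Q\cap H$ if $A(\sigma)$ is non-empty and all its patterns have $b$ at $j$. Here $\sigma$ is read from the encoding of that message. Let $d_b(j)$ be the total probability of the split sets that demand $b$ at $j$ under the true message $x$. The attack writes at each $j\in H$ a bit $b$ that maximizes $d_b(j)$. The sets with an unmet demand then have total probability at most
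\[
\sum_{j\in H}\min\{d_0(j),d_1(j)\}\le\sum_{j\in H}\sqrt{d_0(j)d_1(j)} .
\]
Fix two split sets containing $j$, and consider the event that the first demands $0$ and the second demands $1$ at $j$. Under $\mu_1$ it never occurs, because the codeword itself meets all demands. It depends on at most four positions outside $H$, so under $\mu_0$ it has probability at most $\eta$.

Let $m_j$ be the probability that $Q$ is split and contains $j$. We have shown that $\E_x d_0(j)d_1(j)\le\eta m_j^2$, and clearly $\sum_{j\in H}m_j\le2$. By Jensen's inequality, $Q$ has an unmet demand with probability at most $2\sqrt\eta$. If $A(\sigma)$ has subcube type and all demands of $Q$ are met, then $Q$ is fooled. The attack therefore succeeds with probability at least $\E_QP_Q-\eta-2\sqrt\eta$.

\paragraph{Analysis.}
Use the first attack with probability $3/4$ and the second with probability $1/4$. By Lemma~\ref{lem:types}, the decoder outputs $1$ with probability at least
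\[
\frac{35}{96}-\eta-\frac{\sqrt\eta}{2}=\frac{35}{96}-\frac{11}{400}>\frac13 .
\]
Some fixed message with $x_i=0$ and some fixed corruption of $H$ achieve this probability, which is a contradiction. This proves Theorem~\ref{thm:nonlinear}, up to Lemma~\ref{lem:types}.

\paragraph{Proof of Lemma~\ref{lem:types}.}
For independent samples $(\zeta,\sigma)$ and $(\zeta',\sigma')$ we have $W_Q=\Pr[\zeta'\in A(\sigma)]$. This event holds if $\zeta=\zeta'$, and also if $\sigma=\sigma'$. If $Q$ is not split, one of $\zeta$ and $\sigma$ has at most one bit. Then $W_Q\ge1/2$, and we are done.

Now let $Q$ be split, and let $\bar\zeta$ be the bitwise complement of $\zeta$. The set $A(\sigma)$ contains $\zeta$. If it has XOR or OR type, it also contains either $\bar\zeta$ or both patterns of the other parity. Hence
\[
3W_Q+P_Q\ \ge\ \sum_{\zeta}\pi(\zeta)\Bigl(3\pi(\zeta)+\min\bigl\{1,\ 3\pi(\bar\zeta),\ 3(1-\pi(\zeta)-\pi(\bar\zeta))\bigr\}\Bigr).
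\]
Consider one parity, whose two patterns have probabilities $p_1\ge p_2$. Put $w=p_1+p_2$ and $\kappa=\min\{1,3(1-w)\}$. Its two terms in the sum add up to $3w^2-\Lambda$, where
\[
\Lambda=p_1(3p_2-\kappa)_++p_2(3p_1-\kappa)_+
\]
and $(\cdot)_+$ denotes the positive part. Write the values of $w$ for the two parities as $(1\pm\Delta)/2$ with $\Delta\ge0$. The two terms $3w^2$ then add up to $3/2+3\Delta^2/2$. It remains to show that the two losses $\Lambda$ add up to at most $1/24+3\Delta^2/2$.

Suppose $\Delta\le1/3$. For both parities we have $\kappa=1$ and $p_2\le1/3$. The AM--GM inequality gives $\Lambda=p_2(3p_1-1)_+\le(3w-1)^2/12$. These two bounds sum to $(1+9\Delta^2)/24$, as required.

Suppose $\Delta>1/3$, and let $w'=(1-\Delta)/2<1/3$. The lighter parity has $\kappa=1$ and $3p_1<1$, so it has no loss. The heavier parity has $\kappa=3w'$ and $w-w'=\Delta$. If $p_2\le w'$, its loss is $3p_2(p_1-w')_+\le3\Delta^2/4$. If $p_2>w'$, its loss is
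\[
6p_1p_2-3ww'\le\tfrac32w^2-3ww'\le\tfrac32\Delta^2 .
\]
This completes the proof. \qed

\begin{thebibliography}{99}

\bibitem{AGKM23}
O.~Alrabiah, V.~Guruswami, P.~K. Kothari, and P.~Manohar.
A near-cubic lower bound for 3-query locally decodable codes from semirandom CSP refutation.
In \emph{STOC}, 2023.

\bibitem{AS21}
V.~R. Asadi and I.~Shinkar.
Relaxed locally correctable codes with improved parameters.
In \emph{ICALP}, 2021.

\bibitem{BGHSV06}
E.~Ben-Sasson, O.~Goldreich, P.~Harsha, M.~Sudan, and S.~Vadhan.
Robust PCPs of proximity, shorter PCPs, and applications to coding.
\emph{SIAM J. Comput.}, 36(4), 2006.

\bibitem{BHLM09}
E.~Ben-Sasson, P.~Harsha, O.~Lachish, and A.~Matsliah.
Sound 3-query PCPPs are long.
\emph{ACM Trans. Comput. Theory}, 1(2), 2009.

\bibitem{BBC23}
A.~R. Block, J.~Blocki, K.~Cheng, E.~Grigorescu, X.~Li, Y.~Zheng, and M.~Zhu.
On relaxed locally decodable codes for Hamming and insertion-deletion errors.
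In \emph{CCC}, 2023.

\bibitem{CLM26}
K.~Cheng, X.~Li, and S.~Mao.
When relaxation does not help: RLDCs with small soundness yield LDCs.
arXiv:2603.03717, 2026.

\bibitem{CL23}
E.~Chung and K.~G. Larsen.
Stronger 3SUM-Indexing lower bounds.
In \emph{SODA}, 2023.

\bibitem{Efr12}
K.~Efremenko.
3-query locally decodable codes of subexponential length.
\emph{SIAM J. Comput.}, 41(6), 2012.

\bibitem{GGK15}
O.~Goldreich, T.~Gur, and I.~Komargodski.
Strong locally testable codes with relaxed local decoders.
In \emph{CCC}, 2015.

\bibitem{GKMM25}
E.~Grigorescu, V.~M. Kumar, P.~Manohar, and G.~Mon.
Relaxed vs.\ full local decodability with few queries: Equivalence and separations for linear codes.
arXiv:2511.02633, 2025.

\bibitem{GMWZ25}
T.~Gur, D.~Minzer, G.~Weissenberg, and K.~Z. Zheng.
3-query RLDCs are strictly stronger than 3-query LDCs.
arXiv:2512.12960, 2025.

\bibitem{Has01}
J.~H{\aa}stad.
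Some optimal inapproximability results.
\emph{J. ACM}, 48(4), 2001.

\bibitem{KT00}
J.~Katz and L.~Trevisan.
On the efficiency of local decoding procedures for error-correcting codes.
In \emph{STOC}, 2000.

\bibitem{KW04}
I.~Kerenidis and R.~de~Wolf.
Exponential lower bound for 2-query locally decodable codes via a quantum argument.
\emph{J. Comput. Syst. Sci.}, 69(3), 2004.

\bibitem{LR99}
T.~Leighton and S.~Rao.
Multicommodity max-flow min-cut theorems and their use in designing approximation algorithms.
\emph{J. ACM}, 46(6), 1999.

\bibitem{Raz98}
R.~Raz.
A parallel repetition theorem.
\emph{SIAM J. Comput.}, 27(3), 1998.

\bibitem{ST00}
A.~Samorodnitsky and L.~Trevisan.
A PCP characterization of NP with optimal amortized query complexity.
In \emph{STOC}, 2000.

\bibitem{Yek08}
S.~Yekhanin.
Towards 3-query locally decodable codes of subexponential length.
\emph{J. ACM}, 55(1), 2008.

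\end{thebibliography}
\end{document}
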